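\documentclass{amsart}

\usepackage{amsmath, amsfonts, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}[1]{\mathcal{#1}}
\DeclareMathOperator{\Area}{Area}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title[Isoperimetric Functions for Normal Subgroups]{Isoperimetric Functions for Normal Subgroups of Right-Angled Artin Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finitely presented normal subgroup of a right-angled Artin group has a polynomial isoperimetric function. For the kernel of any homomorphism to $\Z$ one may take $n^4$. For kernels of homomorphisms to $\Z^2$ there is no bound on the degree, even within a single right-angled Artin group. We also obtain the optimal bound $n^4$ for finitely presented subgroups of a direct product of three free groups, in place of the known bound $n^9$.
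\end{abstract}

\maketitle

\section{Introduction}

Normal subgroups of right-angled Artin groups have been a principal source of groups with unusual finiteness properties since the work of Bestvina and Brady \cite{BB}. It is known which of them are finitely presented \cite{MMV, CL}. Their Dehn functions are understood only for special families.

Let $\Delta$ be a finite flag complex with vertex set $V$. Its right-angled Artin group is
\[A = \langle V \mid [u,v] \text{ for each edge $\{u,v\}$ of $\Delta$} \rangle,\]
and its \emph{Bestvina-Brady group} is the kernel of the map $A \to \Z$ sending every $v \in V$ to $1$. Dison \cite{Dison} proved that $n^4$ is an isoperimetric function for every finitely presented Bestvina-Brady group. Abrams, Brady, Dani, Duchin and Young \cite{ABDDY} gave a geometric proof, and Chang, Garc\'ia-Mej\'ia and Migliorini \cite{CGM} have since computed the Dehn function of each of these groups. For a general finitely presented kernel of a map $A \to \Z^r$, the best bound of which we are aware is the exponential one that follows from work of Llosa Isenrich \cite{LI}. Our aim is to give a polynomial bound for all finitely presented normal subgroups.

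\begin{thm} \label{main}
Let $N$ be a finitely presented normal subgroup of a right-angled Artin group $A$, and let $\delta_N$ be its Dehn function.
\begin{enumerate}
\item There is an integer $k$ such that $\delta_N(n) \preceq n^k$.
\item If $A/N \cong \Z$ then $\delta_N(n) \preceq n^4$.
\end{enumerate}
\end{thm}

Normality cannot be omitted, since Bridson \cite{Bridson} has found finitely presented subgroups of right-angled Artin groups with exponential Dehn function. The exponent in (ii) is attained by Bestvina-Brady groups \cite{BRS, CGM}. We do not determine the least exponent in (i), but we show that it cannot be bounded in terms of the groups $A$ and $A/N$. In particular Dison's universal bound has no analogue for the quotient $\Z^2$.

\begin{thm} \label{lower}
There is a right-angled Artin group $A$ on $15$ generators such that, for every $k \in \N$, some epimorphism $A \to \Z^2$ has a finitely presented kernel $N$ with $\delta_N(n) \succeq n^k$.
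\end{thm}

Polynomial lower bounds of arbitrary degree were previously obtained for subgroups of right-angled Artin groups by Brady and Soroko \cite{BS}, and for subgroups of direct products of free groups by Llosa Isenrich and Tessera \cite{LT}. In those constructions the ambient group varies with the degree. The distortion of normal subgroups of right-angled Artin groups, on which our examples depend, was studied by Tran \cite{Tran}.

Part (ii) of Theorem~\ref{main} comes from a criterion which applies to free abelian quotients of any rank, and which has a second consequence.

\begin{thm} \label{products}
Let $S$ be a subgroup of a direct product of $k$ limit groups. If $S$ is of type $F_m$ for some $m \geq \max\{2, 2k/3\}$ then $\delta_S(n) \preceq n^4$. In particular this holds for every finitely presented subgroup of a direct product of three free groups.
\end{thm}

For subgroups of type $F_{k-1}$ in a product of $k \geq 3$ free groups, Dison \cite{Thesis} gave polynomial bounds. Ascari, Bertolotti, Italiano, Llosa Isenrich and Migliorini \cite{ABI1} made these uniform, and extended them to limit groups, with degree $9$ for $k=3$, degree $5$ for $k=4$ and degree $4$ for $k \geq 5$. They also proved a quartic lower bound for the kernel of a map $F_r \times F_r \times F_r \to \Z^r$ which is onto on each factor, for $r \geq 2$, and a matching upper bound for $r=2$ \cite{ABI1, ABI2}. Thus Theorem~\ref{products} is sharp, and these kernels have Dehn function $\simeq n^4$ for all $r \geq 2$.

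As in \cite{GS, Dison, ABDDY, ABI1}, we fill a loop in the ambient group and then push the filling towards the kernel of a map $h$ to $\Z^r$. For the quartic bounds we push along paths whose images under $h$ follow straight segments, so that each cell sees only one direction of $\Z^r$. For the polynomial bound we decrease the Euclidean norm of $h$ in stages, as in the argument of Renz that is made quantitative in \cite{LI}. Each stage multiplies the area by a constant. The new point is to change the size of the cells as we go, which allows the norm to be halved in boundedly many stages.

Section~2 sets up the filling invariants and proves a quantitative form of the classical carrier lemma. Section~3 contains the criterion for abelian extensions and the proof of Theorem~\ref{products}. We prove Theorem~\ref{main} in Section~4, and construct the examples for Theorem~\ref{lower} in Section~5.

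\section{Filling Functions}

This section collects the tools we use to compare areas in different complexes. All $2$-complexes are combinatorial, and connected spaces are understood to be non-empty. For background see \cite{BH, BRS}.

\subsection{Area Functions}

Let $\gamma$ be an edge loop, of length $|\gamma|$, in a $2$-complex $Y$. Its \emph{area} $\Area_Y(\gamma)$ is the least $m$ for which $\gamma$ is homotopic in the $1$-skeleton to a product of $m$ conjugates of boundaries of $2$-cells, with either orientation. It is $\infty$ if there is no such $m$.

The \emph{Dehn function} $\delta_G(n)$ of a finitely presented group $G$ is the greatest area of a loop of length at most $n$ in the Cayley $2$-complex of a finite presentation. We write $f \preceq g$ if $f(n) \leq Cg(Cn+C)+Cn+C$ for some constant $C$ and all $n$, and $f \simeq g$ if also $g \preceq f$. Up to $\simeq$, the Dehn function is independent of the presentation and unchanged on passing to a subgroup of finite index. An \emph{isoperimetric function} for $G$ is any $f$ with $\delta_G \preceq f$.

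\begin{defn}
A \emph{path map} $\phi : Y \to Y'$ sends vertices to vertices and directed edges to possibly constant edge paths, compatibly with endpoints and reversal. It has \emph{cost} at most $C$ if $\Area_{Y'}(\phi(\partial c)) \leq C$ for every $2$-cell $c$ of $Y$.
\end{defn}

A path map of cost at most $C$ multiplies the area of a null-homotopic loop by at most $C$. In a simplicial complex we specify paths by listing their vertices, ignoring consecutive repetitions.

Up to isomorphism there are only finitely many $2$-complexes with a bounded number of cells, all of bounded perimeter. Hence a loop of bounded length in a simply connected complex of this kind has bounded area. We will use this without further comment.

\subsection{Area-Radius Pairs and Heights} \label{heights}

Let $G = \langle \mc{A} \mid \mc{R} \rangle$ be a finite presentation with Cayley $2$-complex $X$ and word metric $d$. Let $h : G \to \Z^r$ be an epimorphism with kernel $N$. The \emph{height} of $g \in G$ is the Euclidean norm $\|h(g)\|$. Write $X(t)$ for the subcomplex of $X$ formed by the cells whose vertices all have height at most $t$.

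\begin{defn}
An \emph{area-radius pair} for the presentation is a pair of non-decreasing functions $\alpha, \rho : \N \to \N$, with $\alpha(n), \rho(n) \geq n$, such that every word of length at most $n$ representing $1$ is freely equal to a product of at most $\alpha(n)$ words $x R^{\pm1} x^{-1}$ with $R \in \mc{R}$ and $|x| \leq \rho(n)$.
\end{defn}

Given such a pair and $t_0 \geq 0$, there is a constant $C$ such that
\begin{equation} \label{radius}
\Area_{X(C\rho(n))}(\gamma) \leq \alpha(n) \quad \text{for all $n \geq 1$ and all loops $\gamma$ in $X(t_0)$ with $|\gamma| \leq n$.}
\end{equation}
Every finite presentation of a CAT(0) group has an area-radius pair with $\alpha$ quadratic and $\rho$ linear; see \cite[Proposition~III.$\Gamma$.1.6]{BH} and \cite[Section~2]{Dison}. Right-angled Artin groups \cite{CD} and limit groups \cite{AB} are CAT(0), and the class of CAT(0) groups is closed under direct products and passage to subgroups of finite index.

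For $D \geq 1$ let $Z(t,D)$ be the simplicial $2$-complex whose vertices are the elements of $G$ of height at most $t$, and whose simplices are the sets of at most three vertices having diameter at most $D$. A loop in $X(t)$ determines a loop in $Z(t,D)$, which we denote by the same letter.

\begin{lem} \label{kernel}
Let $N$ be finitely presented and let $f$ be non-decreasing. Suppose that for every $t_0 \geq 0$ there are constants $t \geq t_0$, $D$ and $C$ such that all loops of length at most $n$ in $X(t_0)$ have area at most $Cf(n)$ in $Z(t,D)$. Then $\delta_N \preceq f$.
\end{lem}

\begin{proof}
Let $X_N$ be the Cayley $2$-complex of a finite presentation of $N$. Writing its generators as words in $\mc{A}$ gives, for some $t_0$, a path map $\iota : X_N \to X(t_0)$ which is the identity on $N$ and multiplies lengths by at most a constant $C_1$. Take $t$, $D$ and $C$ as in the statement.

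The vertices of $Z(t,D)$ lie in finitely many cosets of $N$. We may therefore assign to each vertex $g$ an element $\phi(g) \in N$ at bounded distance from it, with $\phi(g) = g$ for $g \in N$. Extend $\phi$ to a path map $Z(t,D) \to X_N$ by sending edges to geodesics. These have bounded length because balls in $G$ are finite, so $\phi$ has cost at most some $C_2$. For each edge $e$ of $X_N$ the loop $e \cdot \phi\iota(e)^{-1}$ has bounded length, and so has area at most some $C_3$. Hence a loop of length at most $n$ in $X_N$ has area at most $C_2Cf(C_1n) + C_3n$.
\end{proof}

\subsection{Carriers}

There will usually be several directions in which a given cell can be pushed. We keep track of all of them at once.

\begin{defn}
A \emph{carrier} on a $2$-complex $Y$ assigns a simplicial complex $K(c)$ to each cell $c$ in such a way that:
\begin{enumerate}
\item $K(c)$ is a subcomplex of $K(c')$ whenever $c'$ is in the boundary of $c$;
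\item $K(c)$ is simply connected if $c$ is a vertex, connected if $c$ is an edge, and non-empty if $c$ is a $2$-cell.
\end{enumerate}
It is \emph{$M$-bounded} if each $K(c)$ has at most $M$ vertices and each $2$-cell of $Y$ has perimeter at most $M$. The \emph{total complex} $Y^K$ is the $2$-complex whose cells are the products $c \times \tau$, where $\tau$ is a non-empty simplex of $K(c)$ and $\dim c + \dim \tau \leq 2$. We write $\pi : Y^K \to Y$ for the projection.
\end{defn}

\begin{prop} \label{carrier}
For each $M$ there is a constant $C$ such that, for every $M$-bounded carrier $K$ on a $2$-complex $Y$ and every loop $\gamma$ in $Y^K$,
\[\Area_{Y^K}(\gamma) \leq C \big( \Area_Y(\pi\gamma) + |\gamma| \big).\]
\end{prop}

\begin{proof}
Choose a vertex $k_c$ in each $K(c)$. For each vertex $(y,k)$ of $Y^K$ choose a shortest path $\mu(y,k)$ in $y \times K(y)$ from $(y,k_y)$ to $(y,k)$. Define a path map $\psi : Y \to Y^K$ by sending $y$ to $(y,k_y)$, and an edge $e$ from $y$ to $y'$ to
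\[\mu(y,k_e) \cdot (e \times k_e) \cdot \mu(y',k_e)^{-1}.\]

We claim that if $f$ is an edge of $Y^K$ from $x$ to $x'$, then the loop
\[\mu(x) \cdot f \cdot \mu(x')^{-1} \cdot \psi(\pi f)^{-1}\]
has area at most a constant $C_1 = C_1(M)$. If $f$ lies in $y \times K(y)$, this is a loop of length at most $2M+1$ in the simply connected $2$-skeleton of $K(y)$. Otherwise $f = e \times k$ for an edge $e$ from $y$ to $y'$. Take a path $\omega$ of length at most $M$ from $k$ to $k_e$ in $K(e)$. At most $M$ squares convert $f$ into $(y \times \omega) \cdot (e \times k_e) \cdot (y' \times \omega)^{-1}$. What remains is to fill one loop of length at most $3M$ in each of $K(y)$ and $K(y')$. This proves the claim.

It follows that, for any loop $\gamma$ in $Y^K$, each of $\Area(\gamma)$ and $\Area(\psi\pi\gamma)$ is at most the other plus $C_1|\gamma|$. Applying this to the boundary of $c \times k_c$, for each $2$-cell $c$ of $Y$, shows that $\psi$ has cost at most $1+C_1M$. Therefore $\Area_{Y^K}(\gamma) \leq (1+C_1M)\Area_Y(\pi\gamma) + C_1|\gamma|$.
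\end{proof}

\section{Isoperimetric Functions for Abelian Extensions}

We keep the notation of Section~\ref{heights}. In this section we show that if $G$ has enough commuting subgroups with large image in $\Z^r$, then fillings in $X(T)$ can be pushed into $N$ at a cost of order $T^2$ per cell, whatever the value of $r$.

Let $(H_i)_{i \in I}$ be a finite family of subgroups of $G$. Given a finite non-empty set $Q$ and a subset $\mc{B} \subseteq \mc{A}$, define a flag complex $K_Q(\mc{B})$ as follows. Its vertices are the pairs $(i,q) \in I \times Q$ such that $H_i$ centralises $\mc{B}$. Distinct vertices $(i,q)$ and $(j,q')$ are adjacent when $[H_i,H_j]=1$. For $i=j$ this means that $H_i$ is abelian.

\begin{defn}
The family $(H_i)_{i \in I}$ is \emph{admissible} if each $h(H_i)$ has finite index in $\Z^r$ and, for every finite non-empty set $Q$:
\begin{enumerate}
\item $K_Q(\emptyset)$ is simply connected;
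\item $K_Q(\{a\})$ is connected for each $a \in \mc{A}$;
\item $K_Q(\mc{B})$ is non-empty whenever $\mc{B}$ is the set of generators occurring in a relator.
\end{enumerate}
\end{defn}

\begin{thm} \label{criterion}
Suppose that $N$ is finitely presented and that $G$ has an admissible family. If $(\alpha,\rho)$ is an area-radius pair for $\langle \mc{A} \mid \mc{R} \rangle$ then $\delta_N \preceq \alpha\rho^2$.
\end{thm}

\begin{proof}
We first construct, for $i \in I$ and $q \in \Z^r$, a function $\lambda_{i,q} : [0,1] \to H_i$ whose image under $h$ follows the segment from $0$ to $-q$. For each $i$ fix $z_1, \ldots, z_r \in H_i$ whose images form a basis of $\R^r$, and write $-q = \sum x_j h(z_j)$. Start at the identity and, as $s$ increases, multiply on the right by $z_j^{\operatorname{sgn} x_j}$ whenever $s|x_j|$ is a positive integer, taking simultaneous events in order of $j$. Then $h\lambda_{i,q}(s) = \sum \operatorname{sgn}(x_j) \lfloor s|x_j| \rfloor h(z_j)$, and there is a constant $C_0$, independent of $i$ and $q$, such that
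\begin{equation} \label{straight}
\|h\lambda_{i,q}(s) + sq\| \leq C_0, \qquad
d\big(\lambda_{i,q}(s), \lambda_{i,q}(s')\big) \leq C_0\big(\|q\|\,|s-s'| + 1\big).
\end{equation}
Note that $\lambda_{i,q}(s) = 1$ if $s=0$ or $q=0$.

Fix $t_0$. Choose $b \geq \max\{1,t_0\}$ so that $\|h(g)-h(g')\| \leq b$ whenever $g$ and $g'$ are vertices of a common cell of $X$. For a cell $c$, let $\mc{B}(c)$ be the set of generators labelling its edges and put
\[Q(c) = \{ q \in \Z^r : \|q-h(g)\| \leq b \text{ for every vertex $g$ of $c$} \}.\]
These sets are non-empty and of bounded size. By admissibility, $K(c) = K_{Q(c)}(\mc{B}(c))$ defines a carrier on $X$, which is $M$-bounded for some $M \geq 2$. We restrict it to $Y = X(T)$, where $T \geq b$ is an integer.

Let $g$ be a vertex of $Y$ and let $s$ be a point in a simplex of $K(g)$ of dimension at most $2$. Let the vertices of this simplex be $(i_j,q_j)$ and let $s_j$ be the barycentric coordinates of $s$. Define
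\[\Phi(g,s) = g \prod_j \lambda_{i_j,q_j}(s_j).\]
The subgroups containing the different factors commute, and a factor with $s_j=0$ is trivial, so this depends only on $g$ and $s$. It has three properties.
\begin{itemize}
\item[(a)] $\Phi(g,s)$ has height at most $b+3C_0$. Indeed, by \eqref{straight} its image under $h$ is within $3C_0$ of $\sum s_j(h(g)-q_j)$.
\item[(b)] If $s$ and $s'$ lie in a common simplex as above and $|s_j-s_j'| \leq 1/T$ for all $j$, then $d(\Phi(g,s),\Phi(g,s')) \leq 9C_0$. This follows from \eqref{straight}, since $\|q_j\| \leq 2T$ and
\[\Phi(g,s)^{-1}\Phi(g,s') = \prod_j \lambda_{i_j,q_j}(s_j)^{-1}\lambda_{i_j,q_j}(s_j').\]
\item[(c)] If $e$ is an edge of $Y$ from $g$ to $ga$ labelled $a$, and $s$ lies in $K(e)$, then $\Phi(ga,s) = \Phi(g,s)a$. This holds because each $H_{i_j}$ centralises $a$.
\end{itemize}

Subdivide each edge $g \times \tau$ of $Y^K$ into $T$ equal edges, each triangle $g \times \tau$ regularly into $T^2$ triangles, and each square $e \times \tau$ into $T$ quadrilaterals. Applying $\Phi$ to the subdivision points defines a path map
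\[\Phi : Y^K \to Z = Z(b+3C_0,\, 9C_0+M).\]
The target does not depend on $T$. By (a)--(c), the image of the boundary of a triangle $g \times \tau$ has area at most $T^2$, and that of a square has area at most $2T$. The remaining $2$-cells are products of a $2$-cell of $Y$ with a vertex. By (c), the boundary of such a cell goes to a loop of length and diameter at most $M$, which has area at most $M$. So $\Phi$ has cost at most $MT^2$.

Now let $\gamma$ be a loop of length at most $n$ in $X(t_0)$, with $n \geq 1$. Since $b \geq t_0$, we have $0 \in Q(c)$ for all vertices and edges $c$ of $\gamma$. Lift each edge $e$ of $\gamma$ to $e \times k$ for some vertex $k$ of $K_{\{0\}}(\mc{B}(e))$, and join consecutive lifts by paths of length at most $|I|$ in $K_{\{0\}}(\emptyset)$. The resulting loop $\tilde\gamma$ has length at most $(|I|+1)n$ and projects to $\gamma$. Moreover $\Phi\tilde\gamma = \gamma$, because $\lambda_{i,0}$ is constantly $1$.

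By \eqref{radius} we may take $T$ to be at most a constant times $\rho(n)$, with $\Area_Y(\gamma) \leq \alpha(n)$. Proposition~\ref{carrier} gives
\[\Area_Z(\gamma) \leq MT^2 \cdot C\big(\alpha(n) + (|I|+1)n\big),\]
and the theorem follows from Lemma~\ref{kernel}.
\end{proof}

We now apply this to direct products. The algebraic reductions in the next two proofs are standard; compare \cite{BHMS, ABI1}.

\begin{prop} \label{three}
Let $G_1$, $G_2$, $G_3$ be CAT(0) groups and let $S \leq G_1 \times G_2 \times G_3$ be finitely presented. If the projection $S_{ij}$ of $S$ to $G_i \times G_j$ has finite index for all $i \neq j$, then $\delta_S(n) \preceq n^4$.
\end{prop}

\begin{proof}
The subgroup $H_i = \bigcap_{j \neq i} (G_i \cap S_{ij})$ has finite index in $G_i$. Put $G = H_1 \times H_2 \times H_3$ and $S' = S \cap G$, so that $S'$ has finite index in $S$. If $g,g' \in H_1$ then $S$ contains elements $(g,1,x)$ and $(g',y,1)$, and hence contains their commutator $([g,g'],1,1)$. By symmetry $S' \supseteq [G,G]$. Let $h : G \to \Z^r$ be the map onto the quotient of $G/S'$ by its torsion subgroup. Then $S'$ has finite index in $N = \ker h$. Since $S'$ projects to a subgroup of finite index in each pair of factors, each $H_iS'$ has finite index in $G$. So each $h(H_i)$ has finite index in $\Z^r$.

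Present $G$ using finite presentations of the $H_i$ and the commutators of generators from different factors. The complex $K_Q(\mc{B})$ is the join of three subcomplexes, one for each $i$, and the $i$th is non-empty if $\mc{B}$ contains no generator of $H_i$. A join of three non-empty complexes is simply connected, a join of at least two is connected, and no relator involves all three factors. Thus $(H_1,H_2,H_3)$ is admissible. As $G$ is CAT(0), Theorem~\ref{criterion} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{products}]
Embed $S$ in $P \times E$, where $E$ is free abelian of finite rank and $P$ is a product of $l$ limit groups, with $l \leq k$ as small as possible. Finitely generated subgroups of limit groups are limit groups, so we may assume that $S$ projects onto each factor of $P$. Abelian limit groups are free abelian, so by minimality each factor of $P$ is non-abelian. Each also meets $S$ non-trivially, since otherwise it could be deleted.

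Let $\overline{S}$ be the projection of $S$ to $P$. Put $E_1 = S \cap E$ and choose $E_2 \leq E$ so that $E_1 \times E_2$ has finite index in $E$. Then $S$ has the subgroup of finite index $E_1 \times S_0$, where $S_0 = S \cap (P \times E_2)$, and $S_0$ projects isomorphically onto a subgroup of finite index in $\overline{S}$. Hence $\overline{S}$ is of type $F_m$ and $\delta_S(n) \preceq \delta_{\overline{S}}(n) + n^2$.

If $l \leq 1$ then $\overline{S} = P$ is CAT(0). Otherwise we use a theorem of Kochloukova \cite{Koch}: if a subgroup of a product of $l$ non-abelian limit groups projects onto each factor, meets each factor non-trivially and is of type $F_s$ with $2 \leq s \leq l$, then its projection to any $s$ factors has finite index. If $l \leq m$ it follows that $\overline{S}$ has finite index in $P$, and so is CAT(0). If $l > m$ then $l \geq 3$, and we divide the factors into three blocks, each of size at least $\lfloor l/3 \rfloor$. Any two blocks together contain at most $\lceil 2l/3 \rceil \leq m$ factors, so Proposition~\ref{three} applies to $\overline{S}$.
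\end{proof}

\section{Proof of Theorem \ref{main}}

Write $A$ as a direct product of directly indecomposable right-angled Artin groups. If $N$ meets a factor trivially then it embeds as a normal subgroup of the product of the others. So we may assume that $N$ is non-trivial and meets every factor non-trivially. Casals-Ruiz and Lopez de Gamiz Zearra \cite{CL} prove that the quotient of $A$ by any finitely generated normal subgroup with this property is finite-by-abelian. Hence $N$ has finite index in the kernel of an epimorphism $h : A \to \Z^r$. For both parts of the theorem it is therefore enough to treat $N = \ker h$ with $r \geq 1$. We use the notation of Section~\ref{heights} for the standard presentation of $A$.

We regard simplices of $\Delta$, including the empty one, as subsets of $V$. For $U \subseteq V$ and a simplex $\sigma$, let $\Delta(U,\sigma)$ be the full subcomplex of $\Delta$ on those vertices of $U$ which commute with every element of $\sigma$. Call $U$ \emph{good} if $\Delta(U,\sigma)$ is simply connected for $\sigma = \emptyset$, connected whenever $|\sigma|=1$, and non-empty whenever $|\sigma|=2$.

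By the theorem of Meier, Meinert and VanWyk \cite{MMV} (see also \cite{BG}), a non-zero homomorphism $\chi : A \to \Z$ has finitely presented kernel if and only if $U = \{v \in V : \chi(v) \neq 0\}$ is good. In those references the conditions are stated only for $\sigma$ disjoint from $U$. For other $\sigma$ they are automatic, since $\Delta(U,\sigma)$ is then a cone.

\begin{lem} \label{good}
If $h(V \smallsetminus U)$ does not span $\R^r$ then $U$ is good.
\end{lem}

\begin{proof}
Compose $h$ with a non-zero homomorphism $\Z^r \to \Z$ vanishing on $h(V \smallsetminus U)$. The kernel of the composite contains $N$ with quotient $\Z^{r-1}$, so it is finitely presented. Thus $U$ contains a good set.

It remains to show that if $W$ is good and $u \notin W$ then $W \cup \{u\}$ is good. The complex $\Delta(W \cup \{u\},\sigma)$ either equals $\Delta(W,\sigma)$ or is obtained from it by attaching a cone along $\Delta(W,\sigma \cup \{u\})$. The base of this cone is connected if $\sigma = \emptyset$ and non-empty if $|\sigma|=1$. So all three conditions are preserved.
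\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(ii)]
Here $r=1$, and $U = \{v : h(v) \neq 0\}$ is good. Consider the family of subgroups $\langle v \rangle$ with $v \in U$. For a simplex $\sigma$ and $q_0 \in Q$, the map $(v,q) \mapsto (v,q_0)$ retracts $K_Q(\sigma)$ onto a copy of $\Delta(U,\sigma)$. It is homotopic to the identity, since each simplex and its image lie in a common simplex. Thus the family is admissible, and Theorem~\ref{criterion} applies.
\end{proof}

The rest of the section is concerned with part (i). A \emph{flat} is a coset $g\langle\sigma\rangle$, where $\sigma$ is a simplex of $\Delta$. It is identified with $\Z^\sigma$, uniquely up to translation. In these coordinates $h$ is affine and, as one sees by abelianising, $d$ is the $\ell^1$-metric. We use two families of $2$-complexes, both having as vertices the elements of $A$ of height at most $t$.

\begin{defn}
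The complex $F(t,\ell)$ is the subcomplex of $Z(t,\ell)$ consisting of the simplices which lie in a flat.

The complex $Y(t,\ell)$ has an edge labelled $v$ between vertices $g$ and $gv^i$ whenever $v \in V$ and $0 < i \leq \ell$. It has a triangle for each $3$-cycle of edges with the same label, and a rectangle for each $4$-cycle of edges with vertices $g, gu^i, gu^iv^j, gv^j$, where $\{u,v\}$ is an edge of $\Delta$. We write $\sigma(c)$ for the set of labels of the edges of a cell $c$.
\end{defn}

Both complexes contain the $1$-skeleton of $X(t)$, and $Y(t,1) = X(t)$. The vertex set of a cell of $Y(t,\ell)$ has diameter at most $2\ell$.

Put $L = \max_{v \in V}\|h(v)\|$, so $L \geq 1$. If $W \subseteq V$ and $h(W)$ spans $\R^r$, then $\max_{v \in W}|\langle x,h(v)\rangle|$ has a positive minimum over unit vectors $x$. Let $\theta$ be the least of these minima. Then, for every $x \neq 0$,
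\begin{equation} \label{theta}
\{ h(v) : v \in V,\ |\langle x,h(v)\rangle| < \theta\|x\| \} \text{ does not span } \R^r.
\end{equation}
Fix integers
\[J \geq (4L+4)/\theta, \qquad B \geq \max\{4,\, 2L^2J/\theta\}, \qquad D = 2J+2.\]
The constants in the next two lemmas depend only on $A$ and $h$. The first lemma lowers a filling by an amount comparable to the size of its cells.

\begin{lem} \label{push}
There is a constant $C$ such that, for every integer $\ell \geq 1$, every $t \geq B\ell$ and every loop $\gamma$ in $X(t-2\ell)$,
\[\Area_{F(t-2\ell,\,D\ell)}(\gamma) \leq C\big(\Area_{Y(t,\ell)}(\gamma) + |\gamma|\big).\]
\end{lem}

\begin{proof}
Put $m = J\ell$ and $Y = Y(t,\ell)$. Say that $z \in A$ \emph{lowers} a cell $c$ of $Y$ if $gz$ has height at most $t-2\ell$ for every vertex $g$ of $c$. Let $K(c)$ be the flag complex whose vertices are those elements of $\{1\} \cup \{v^{\pm m} : v \in V\}$ which lower $c$ and centralise $\sigma(c)$, two being adjacent when they commute. Clearly $K(c) \subseteq K(c')$ if $c'$ is in the boundary of $c$. We check that $K$ is a carrier.

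If $1$ lowers $c$ then $K(c)$ is a cone. Otherwise $c$ has a vertex $g$ for which $x = h(g)$ satisfies
\[t/2 \leq t-2\ell < \|x\| \leq t.\]
Let $U$ be the set of $v \in V$ such that $v^m$ or $v^{-m}$ lowers $c$. They cannot both do so, because $x$ is the midpoint of $h(gv^m)$ and $h(gv^{-m})$. Non-trivial powers of two generators commute exactly when the generators do, so $K(c) \cong \Delta(U,\sigma(c))$.

Suppose that $|\langle x,h(v)\rangle| \geq \theta\|x\|$. The choice of $B$ gives $mL^2 \leq \theta t/2 \leq \theta\|x\|$. So for one choice of sign,
\[\|x \pm mh(v)\|^2 \leq \|x\|^2 - 2\theta m\|x\| + m^2L^2 \leq \|x\|^2 - \theta m\|x\|,\]
and therefore
\[\|x \pm mh(v)\| \leq \|x\| - \theta m/2 \leq t - (2L+2)\ell.\]
Every vertex of $c$ has image within $2L\ell$ of $x$, so $v \in U$. By \eqref{theta} and Lemma~\ref{good}, $U$ is good. Since $|\sigma(c)| \leq \dim c$, the complex $K(c)$ has the required connectivity. Thus $K$ is an $M$-bounded carrier with $M = \max\{4, 2|V|+1\}$.

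Map each vertex $(g,z)$ of $Y^K$ to $gz$, which has height at most $t-2\ell$. For a cell $c \times \tau$, the elements of $\sigma(c)$ and the generators whose powers occur in $\tau$ all commute. Hence the vertices of $c \times \tau$, of which there are at most four, are mapped to a subset of a flat with diameter at most $2\ell+2m = D\ell$. We obtain a path map $Y^K \to F(t-2\ell,D\ell)$ of cost at most $2$.

The identity lowers every edge of $\gamma$, so $\gamma \times 1$ is a loop in $Y^K$. Both $\pi$ and the map just constructed send it to $\gamma$. Now apply Proposition~\ref{carrier}.
\end{proof}

The second lemma makes the cells small again, while giving back only half of the height that was gained.

\begin{lem} \label{subdivide}
There are constants $C$ and $\ell_0$ such that, for every even integer $\ell \geq \ell_0$, every $t \geq 0$ and every loop $\gamma$ in $X(t)$,
\[\Area_{Y(t+\ell,\,\ell/2)}(\gamma) \leq C\Area_{F(t,\,D\ell)}(\gamma).\]
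\end{lem}

\begin{proof}
Put $\ell_0 = 8L|V|$ and fix an integer $P \geq 8LD$. We construct path maps
\[F(t,D\ell) \longrightarrow F\big(t+\ell/2,\, \ell/(4L)\big) \longrightarrow Y(t+\ell,\, \ell/2)\]
which fix the edges of $X(t)$ and have cost bounded independently of $t$ and $\ell$.

For the first, view a simplex of $F(t,D\ell)$ as a possibly degenerate affine simplex in $\R^\sigma \supseteq \Z^\sigma$. Subdivide it regularly, cutting each edge into $P$ equal parts, and round all coordinates of the subdivision points down to integers. The resulting elements of $A$ lie in the smallest flat containing the simplex and do not depend on the choice of coordinates. In particular the construction on a triangle restricts to that on its edges. By convexity of the norm, these elements have height at most $t+L|V| \leq t+\ell/2$. Neighbouring ones are at distance at most $D\ell/P + |V| \leq \ell/(4L)$. This defines the first map, with cost at most $P^2$.

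For the second, orient each edge and send it to the path which changes the coordinates of its initial vertex into those of its terminal vertex one at a time, in a fixed order of $V$. Given a simplex lying in a flat $\Z^\sigma$, let $E_v \subseteq \Z$ be the set of $v$-coordinates of its vertices, and put $\Pi = \prod_{v \in \sigma} E_v$. Each $E_v$ has at most three elements and has diameter at most $\ell/2$. Every point of $\Pi$ is within $\ell/(2L)$ of a vertex of the simplex, and so has height at most $t+\ell$. Thus $\Pi$ spans in $Y(t+\ell,\ell/2)$ the $2$-skeleton of a product of at most $|V|$ simplices, each of dimension at most $2$. This subcomplex is simply connected, has boundedly many cells, and contains the images of the edges of the simplex. These images have length at most $|V|$, so the second map is well defined and has bounded cost.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(i)]
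Fix $t_0$ and choose $j_0$ with $2^{j_0} \geq \max\{\ell_0,t_0\}$. Let $\gamma$ be a loop of length at most $n$ in $X(t_0)$, with $n \geq 1$, and write
\[a(t,\ell) = \Area_{Y(t,\ell)}(\gamma) + |\gamma|.\]
Let $\ell = 2^j$ with $j > j_0$, and let $t \geq B\ell$. Then $t-2\ell \geq t_0$, so Lemmas~\ref{push} and \ref{subdivide} give
\[a(t-\ell,\ell) \leq a(t-\ell,\ell/2) \leq C_1\, a(t,\ell),\]
where $C_1 \geq 1$ depends only on $A$ and $h$. Apply this in turn with $t = 2B\ell, (2B-1)\ell, \ldots, (B+1)\ell$. Writing $a_j = a(2^{j+1}B, 2^j)$, we obtain
\[a_{j-1} \leq C_1^B a_j \qquad (j > j_0).\]

Since $A$ is CAT(0), \eqref{radius} provides a constant $C_2$, independent of $\gamma$ and $n$, and an integer $j \geq j_0$ such that $2^j \leq C_2n$ and $a_j \leq C_2n^2$. With $\kappa = B\log_2C_1$ it follows that
\[a_{j_0} \leq C_1^{Bj}a_j \leq (C_2n)^{\kappa} \cdot C_2n^2.\]
The identity on vertices defines a path map $Y(2^{j_0+1}B,2^{j_0}) \to Z(2^{j_0+1}B,2^{j_0+1})$ of cost at most $2$. As $\kappa$ does not depend on $t_0$, Lemma~\ref{kernel} gives $\delta_N(n) \preceq n^{\kappa+2}$.
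\end{proof}

\section{Kernels with Dehn Functions of Large Degree}

In this section we prove Theorem~\ref{lower}. We first find highly distorted normal subgroups in a fixed right-angled Artin group. We then convert distortion into area by the usual HNN construction, a variant of the doubling used in \cite{Bridson, BS}.

Let $G$ be the right-angled Artin group of the cycle with vertices $v_1, \ldots, v_{12}$, in that order. Given $k \geq 2$, put $p = 3k+1$ and define an epimorphism $h : G \to \Z^2$ by $h(v_{2j-1}) = (1,j)$ for $1 \leq j \leq 6$ and
\begin{align*}
h(v_2) &= (0,p), & h(v_4) &= (1,p), & h(v_6) &= (-1,p),\\
h(v_8) &= (p,1), & h(v_{10}) &= (p,-1), & h(v_{12}) &= (p,0).
\end{align*}
Let $H = \ker h$. By \cite{BNS, MV}, $H$ is finitely generated provided that, for each non-zero $\chi : G \to \R$ vanishing on $H$, the vertices with $\chi(v) \neq 0$ span a connected subgraph to which every other vertex is adjacent. No two of our twelve vectors are parallel, so $\chi$ vanishes on at most one vertex and the condition holds. Fix a finite symmetric generating set $\mc{S}$ of $H$, with word length $|\cdot|_H$, and consider the elements
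\[w_n = v_{12}^n v_1^{-pn} v_2^n \in H.\]

A \emph{line} is a coset $g\langle v_i \rangle$. It is \emph{even} if $i$ is even. Write $\eta(g) = \|h(g)\|_\infty$, and say that a line is \emph{$R$-low} if it contains a point $g$ with $\eta(g) \leq R$. Left multiplication by $H$ preserves the set of $R$-low lines.

\begin{lem} \label{omega}
There are constants $C, R \geq 1$ such that for each $n > R$ there is a finite set $\Omega \subseteq G$ with the following properties.
\begin{enumerate}
\item $\Omega$ contains a point $g_0$ with $\eta(g_0) \geq n$.
\item The even lines meeting $\Omega$ in exactly one point are all $R$-low, and there are at most $C|w_n|_H+1$ of them.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the vector space over $\Z/2$ with basis the set of lines, on which $G$ acts by left multiplication. Let $W$ be its quotient by the span of the elements $\partial g = \sum_{i=1}^{12} g\langle v_i \rangle$, for $g \in G$. Let $y_i \in W$ be the class of $\langle v_i \rangle$ and put $u_i = y_1 + \cdots + y_i$, so that $u_0 = u_{12} = 0$.

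Define affine transformations of $W$ by $v_i \ast x = v_i(x-u_i)+u_i$. Since $v_iy_i = y_i$, the $i$th of these fixes both $u_i$ and $u_{i-1}$. The transformations for adjacent vertices of the cycle therefore have a common fixed point and commuting linear parts, so they commute. We obtain an affine action $g \ast x = gx+\beta(g)$ of $G$, where $\beta(gg') = \beta(g)+g\beta(g')$. In this action $v_1$ and $v_2$ fix $u_1 = y_1$, while $v_{12}$ fixes $0$. Hence
\begin{equation} \label{cocycle}
w_ny_1 + \beta(w_n) = w_n \ast y_1 = v_{12}^ny_1.
\end{equation}

Choose $C$ and $R$ so that, for each $s \in \mc{S}$, the element $\beta(s)$ is represented by a sum of at most $C$ lines, all $R$-low. Then $\beta(w_n)$ is represented by a sum of at most $C|w_n|_H$ such lines. The line $w_n\langle v_1 \rangle$ is also $R$-low. By \eqref{cocycle} there is a finite set $\Omega \subseteq G$ with
\[\sum_{g \in \Omega} \partial g = v_{12}^n\langle v_1 \rangle + \Sigma,\]
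where $\Sigma$ is a sum of at most $C|w_n|_H+1$ lines, all $R$-low.

The coefficient of a line on the left is the number of its points in $\Omega$, modulo $2$. This proves (ii). The points of $v_{12}^n\langle v_1 \rangle$ have images $(pn+i,i)$ with $i \in \Z$, so they satisfy $\eta \geq pn/2 \geq n > R$. This line therefore does not occur in $\Sigma$, and so it meets $\Omega$. This proves (i).
\end{proof}

\begin{lem} \label{distortion}
For $n > R$ we have $C|w_n|_H + 1 \geq 2(n/R)^k$.
\end{lem}

\begin{proof}
Form the bipartite incidence graph $\mc{T}$ whose vertices are the points of $\Omega$ and the even lines meeting $\Omega$. The six generators of even index are pairwise non-adjacent, so they freely generate a free group, and hence $\mc{T}$ is a finite forest. It has no isolated vertices, and each point of $\Omega$ has valence $6$. So it has at least $4|\Omega|$ leaves. The leaves are the lines in Lemma~\ref{omega}(ii), whence
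\begin{equation} \label{leaves}
4|\Omega| \leq C|w_n|_H + 1.
\end{equation}

Put $\mu = (p+1)/(p-1)$. We claim that through every $g \in G$ there are three even lines on which $\eta \geq \eta(g)/\mu$. Let $h(g) = (x_1,x_2)$ and suppose that $\eta(g) = |x_1|$. If $g'$ lies on the line through $g$ in direction $v_2$, $v_4$ or $v_6$, then $h(g') = (x_1',x_2')$ differs from $h(g)$ by a multiple of $(\epsilon,p)$, with $\epsilon \in \{0,\pm1\}$. Thus
\[(1+1/p)\,\eta(g') \geq |x_1'-\epsilon x_2'/p| = |x_1-\epsilon x_2/p| \geq (1-1/p)\,\eta(g).\]
If $\eta(g) = |x_2|$, use $v_8$, $v_{10}$ and $v_{12}$ instead. This proves the claim.

Take $g_0$ as the root of its component of $\mc{T}$. Suppose that a point $g$ of this component has $\eta(g) > \mu R$. The three lines given by the claim are not $R$-low, so they are not leaves, and at least two of them lead away from the root. So $g$ has two distinct descendants at distance $2$ with $\eta \geq \eta(g)/\mu$. By induction, if $\mu^jR < n$ then there are at least $2^j$ points of $\Omega$ at distance $2j$ from $g_0$ with $\eta \geq n/\mu^j$. Taking $j$ as large as possible gives
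\[|\Omega| \geq \tfrac12 (n/R)^{\log 2/\log\mu}.\]
Since $\log\mu \leq 2/(p-1) = 2/(3k)$ and $\log 2 > 2/3$, the exponent exceeds $k$. The lemma now follows from \eqref{leaves}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
Let $A = G \times (\Z^2 \ast \langle z \rangle)$. This is a right-angled Artin group on $15$ generators, and it does not depend on $k$. Extend $h$ to $A$ by sending $x \mapsto -x$ for $x \in \Z^2$ and $z \mapsto 0$, and let $N$ be the kernel.

Regard $\Z^2 \ast \langle z \rangle$ as an HNN extension of $\Z^2$ over the trivial group. Since $N$ projects onto this factor, it acts on the Bass-Serre tree with one orbit of vertices and one orbit of edges. The stabiliser of the base vertex is $\{(g,h(g)) : g \in G\} \cong G$. The stabiliser of each edge is $H \times 1$, which commutes with the stable letter $z \in N$. Therefore
\[N \cong \langle G, z \mid [z,s] \text{ for } s \in \mc{S} \rangle,\]
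and $N$ is finitely presented.

The word $zw_nz^{-1}w_n^{-1}$ represents the identity and has length $2(p+2)n+2$. In any van Kampen diagram for it, the two $z$-edges of the boundary are joined by a $z$-corridor. A side of this corridor spells a product of elements of $\mc{S}$, one for each $2$-cell, which represents $w_n$. So the diagram has area at least $|w_n|_H$. By Lemma~\ref{distortion}, $\delta_N(n) \succeq n^k$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABDDY} A. Abrams, N. Brady, P. Dani, M. Duchin and R. Young, \emph{Pushing fillings in right-angled Artin groups}, J. London Math. Soc. 87 (2013), 663--688.

\bibitem{AB} E. Alibegovi\'c and M. Bestvina, \emph{Limit groups are CAT(0)}, J. London Math. Soc. 74 (2006), 259--272.

\bibitem{ABI1} D. Ascari, F. Bertolotti, G. Italiano, C. Llosa Isenrich and M. Migliorini, \emph{Dehn functions of subgroups of products of free groups. Part I: Uniform upper bounds}, arXiv:2406.19860.

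\bibitem{ABI2} D. Ascari, F. Bertolotti, G. Italiano, C. Llosa Isenrich and M. Migliorini, \emph{Dehn functions of subgroups of products of free groups. Part II: Precise computations}, arXiv:2502.03180.

\bibitem{BB} M. Bestvina and N. Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997), 445--470.

\bibitem{BNS} R. Bieri, W. D. Neumann and R. Strebel, \emph{A geometric invariant of discrete groups}, Invent. Math. 90 (1987), 451--477.

\bibitem{BRS} N. Brady, T. Riley and H. Short, \emph{The geometry of the word problem for finitely generated groups}, Birkh\"auser, 2007.

\bibitem{BS} N. Brady and I. Soroko, \emph{Dehn functions of subgroups of right-angled Artin groups}, arXiv:1709.04066.

\bibitem{Bridson} M. R. Bridson, \emph{On the subgroups of right-angled Artin groups and mapping class groups}, Math. Res. Lett. 20 (2013), 203--212.

\bibitem{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

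\bibitem{BHMS} M. R. Bridson, J. Howie, C. F. Miller III and H. Short, \emph{Subgroups of direct products of limit groups}, Ann. of Math. 170 (2009), 1447--1467.

\bibitem{BG} K.-U. Bux and C. Gonzalez, \emph{The Bestvina-Brady construction revisited: geometric computation of $\Sigma$-invariants for right angled Artin groups}, J. London Math. Soc. 60 (1999), 793--801.

\bibitem{CL} M. Casals-Ruiz and J. Lopez de Gamiz Zearra, \emph{On finitely generated normal subgroups of right-angled Artin groups and graph products of groups}, arXiv:2206.12182.

\bibitem{CGM} Y.-C. Chang, J. Garc\'ia-Mej\'ia and M. Migliorini, \emph{Complete classification of the Dehn functions of Bestvina-Brady groups}, arXiv:2507.07566.

\bibitem{CD} R. Charney and M. W. Davis, \emph{Finite $K(\pi,1)$s for Artin groups}, in Prospects in topology, Ann. of Math. Stud. 138, Princeton Univ. Press, 1995, 110--124.

\bibitem{Dison} W. Dison, \emph{An isoperimetric function for Bestvina-Brady groups}, Bull. London Math. Soc. 40 (2008), 384--394.

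\bibitem{Thesis} W. Dison, \emph{Isoperimetric functions for subdirect products and Bestvina-Brady groups}, Ph.D. thesis, arXiv:0810.4060.

\bibitem{GS} S. M. Gersten and H. Short, \emph{Some isoperimetric inequalities for kernels of free extensions}, Geom. Dedicata 92 (2002), 63--72.

\bibitem{Koch} D. H. Kochloukova, \emph{On subdirect products of type $FP_m$ of limit groups}, J. Group Theory 13 (2010), 1--19.

\bibitem{LI} C. Llosa Isenrich, \emph{From the second BNSR invariant to Dehn functions of coabelian subgroups}, arXiv:2404.12334.

\bibitem{LT} C. Llosa Isenrich and R. Tessera, \emph{Residually free groups do not admit a uniform polynomial isoperimetric function}, Proc. Amer. Math. Soc. 148 (2020), 4203--4212.

\bibitem{MMV} J. Meier, H. Meinert and L. VanWyk, \emph{Higher generation subgroup sets and the $\Sigma$-invariants of graph groups}, Comment. Math. Helv. 73 (1998), 22--44.

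\bibitem{MV} J. Meier and L. VanWyk, \emph{The Bieri-Neumann-Strebel invariants for graph groups}, Proc. London Math. Soc. 71 (1995), 263--280.

\bibitem{Tran} H. C. Tran, \emph{On distortion of normal subgroups}, arXiv:1611.07453.

\end{thebibliography}

\end{document}
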